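# The optimal logarithmic rate in the almost sure invariance principle for sequential and nonuniformly expanding systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Birkhoff sums $S_n$ of sequential expanding systems satisfy $S_n=B(\sigma_n^2)+O(\log\sigma_n)$ almost surely. Here $B$ is a Brownian motion, and $\sigma_n^2=\operatorname{Var}S_n$ may tend to infinity arbitrarily slowly. This rate is optimal; the best previous rate was $\sigma_n^{1/2+\varepsilon}$. We also prove the conjecture of Cuny, Dedecker, Korepanov and Merlevède that the rate $O(\log n)$ holds for nonuniformly expanding maps with exponential tails. Both results follow from a Komlós–Major–Tusnády theorem for martingales, which we obtain by correcting the random clock of the Skorokhod embedding with a predictable rotation.

## 1. Introduction

Let $(\mathcal X_j,\mu_j)_{j\ge0}$ be probability spaces and let $T_j:\mathcal X_{j-1}\to\mathcal X_j$ satisfy $(T_j)_*\mu_{j-1}=\mu_j$. Put $\mathcal T_j=T_j\circ\dots\circ T_1$. For real observables $\phi_j$ on $\mathcal X_j$, set
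$$S_n=\sum_{j=0}^{n-1}\big(\phi_j-\mu_j(\phi_j)\big)\circ\mathcal T_j,\qquad \sigma_n^2=\int S_n^2\,d\mu_0 .$$
An almost sure invariance principle (ASIP) approximates $S_n$, on an extension of the probability space, by sums of independent Gaussian variables.

### 1.1 Previous results

*Sequential systems.* Haydn, Nicol, Török and Vaienti [HNTV, Theorem 3.1], building on Conze and Raugi [CR], assumed $\sigma_n\ge n^{1/4+\delta}$ with $0<\delta<1/4$. They obtained the error $o(\sigma_n^{1-\beta})$ for $\beta<\delta$. Dolgopyat and Hafouta [DH] removed the growth assumption and obtained the error $o(\sigma_n^{1/2+\varepsilon})$ for every $\varepsilon>0$. To my knowledge this is the best known rate.

*Stationary systems.* The optimal rate $O(\log n)$ holds for i.i.d. sums with exponential moments [KMT] and for bounded functionals of irreducible geometrically ergodic Markov chains [MR]. For Hölder observables of nonuniformly expanding maps with exponential tails, Korepanov [Ko] obtained $o(n^\varepsilon)$ using [BLW]. Cuny, Dedecker, Korepanov and Merlevède improved this to $O((\log n)^2)$. They conjectured the rate $O(\log n)$, both for the doubling map and for the whole class [CDKM, Theorem 1.6 and Remark 1.7].

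*Wasserstein rates.* Liu and Wang [LW] obtained the rate $\sigma_n^{-1/2+\varepsilon}$ in the functional central limit theorem for sequential systems. Improving on $\sigma_n^{-1/2}$ is stated in [FW] as an open problem, even for stationary dynamical systems.

### 1.2 New results

Define transfer operators by $\int (Q_jf)g\,d\mu_j=\int f\,(g\circ T_j)\,d\mu_{j-1}$. Let $\mathcal V_j\subset L^\infty(\mu_j)$ be normed algebras containing the constants, with $Q_j\mathcal V_{j-1}\subset\mathcal V_j$. Assume that $\|1\|\le C$, $\|f\|_\infty\le C\|f\|$ and $\|fg\|\le C\|f\|\|g\|$, uniformly in $j$. Our only dynamical hypothesis is summable loss of memory:
$$\|Q_{j+k}\cdots Q_{j+1}f-\mu_j(f)\|\le a_k\|f\|\quad(f\in\mathcal V_j,\ j\ge0,\ k\ge1),\qquad \sum_k a_k<\infty. \tag{ML}$$

**Theorem 1.** *Assume (ML) and $\sup_j\|\phi_j\|<\infty$.*

*(a) If $\sigma_n\to\infty$, then on an extension of $(\mathcal X_0,\mu_0)$ there is a standard Brownian motion $B$ with*
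$$S_n=B(\sigma_n^2)+O(\log\sigma_n)\quad\text{almost surely.}$$
*There are also independent centered Gaussian variables $Z_j$ with*
$$\max_{k\le n}\Big|S_k-\sum_{j<k}Z_j\Big|=O(\log\sigma_n)\ \text{ a.s.},\qquad \sum_{j<n}EZ_j^2=\sigma_n^2+O(1).$$

*(b) For every $p\in[1,\infty)$ there is $C_p$ such that, for each $n$, some coupling with a Brownian motion satisfies*
$$\Big\|\max_{k\le n}|S_k-B(\sigma_k^2)|\Big\|_p\le C_p\log(2+\sigma_n).$$

Consecutive values of $\sigma_k^2$ differ by $O(1)$. So (b) gives the Wasserstein-$p$ rate $O(\sigma_n^{-1}\log\sigma_n)$ in the functional central limit theorem. Section 7 checks that (ML) covers the settings of [HNTV] and [DH].

Next let $T$ be a *nonuniformly expanding* map of a bounded complete separable metric space $(\mathcal X,d)$, as in [CDKM]. Thus there are a closed set $Y$ with a probability measure $m$, an at most countable partition $\mathcal A$ of $Y$, and a return time $r:Y\to\{1,2,\dots\}$ that is constant on each $a\in\mathcal A$. The map $F=T^r$ sends each $a$ bijectively onto $Y$, modulo null sets. For some $\kappa>1$ and $\eta\in(0,1]$, and all $x,y\in a$ and $0\le k\le r(a)$,
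$$d(Fx,Fy)\ge\kappa\, d(x,y),\qquad d(T^kx,T^ky)\le C\,d(Fx,Fy),\qquad \Big|\log\frac{\operatorname{Jac}_mF(x)}{\operatorname{Jac}_mF(y)}\Big|\le C\,d(Fx,Fy)^\eta .$$
Let $\mu_Y$ be the absolutely continuous $F$-invariant probability measure, and $\mu$ the corresponding $T$-invariant probability measure.

**Theorem 2.** *Suppose that $m(r>n)$ decays exponentially. Let $\phi$ be Hölder with $\mu(\phi)=0$. Then there are $\sigma\ge0$ and, on an extension of $(\mathcal X,\mu)$, a standard Brownian motion $B$ with*
$$\sum_{j<n}\phi\circ T^j=B(\sigma^2n)+O(\log n)\quad\text{almost surely.}$$

This is the conjecture of [CDKM]. Theorems 1(a) and 2 are sharp (Section 7). Both follow from the next result.

**Theorem 3.** *Let $(M_j,\mathcal F_j)_{0\le j\le n}$ be a martingale with $M_0=0$ and differences $X_j$. Let $0=t_0\le\dots\le t_n$ be adapted and integrable, and write $\Delta t_j=t_j-t_{j-1}$. Suppose that for some $K>0$, all $j$, all $y\ge0$ and both signs,*
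$$E[(\pm X_j-y)_+\mid\mathcal F_{j-1}]\le K\,P(\pm X_j>y\mid\mathcal F_{j-1}),\tag{M1}$$
$$E[e^{\Delta t_j/K^2}-1\mid\mathcal F_{j-1}]\le 2\,E[\Delta t_j/K^2\mid\mathcal F_{j-1}],\tag{M2}$$
$$\big|E[(M_n-M_j)^2-(t_n-t_j)\mid\mathcal F_j]\big|\le K^2.\tag{M3}$$
*Let $\zeta$ be an $\mathcal F_0$-measurable random element of a Polish space. Then for every $x\ge0$ there is, on an extension, a standard Brownian motion $B$ independent of $\zeta$ with*
$$P\Big(\max_{j\le n}|M_j-B(t_j)|>CK\big(x+\log(2+Et_n/K^2)\big)\Big)\le e^{-x}.$$
*The constant $C$ is absolute. The coupling may depend on $x$.*

If $|X_j|\le K$ and $t_j=EM_j^2$, then (M1) and (M2) are automatic, and only (M3) needs checking.

### 1.3 Method and conventions

The Skorokhod embedding writes $M_j=W(\tau_j)$. The clock error $\tau_n-t_n$ is typically of order $\sqrt n$, which produces the familiar error $n^{1/4}$. We keep the embedding but replace $W$ by a different Brownian motion $B$.

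Section 2 constructs an orthogonal frame that absorbs the clock error, with each vector depending only on the part of the clock already seen. Section 3 uses the increments of $W$ as coordinates of $B$ in this frame. Section 4 estimates the clock and proves Theorem 3. Sections 5 and 6 deduce Theorems 1 and 2.

Several ingredients are borrowed. That predictable rotations preserve Gaussian measure is classical; see [UZ]. The martingale decompositions are Gordin's, in the forms used in [CR] and [KKM2]. Gluing along doubly exponential blocks follows [KMT].

Constants $C,c>0$ may change from line to line, and in Sections 2–4 they are absolute. We use the transfer theorem [Ka, Theorem 6.10]: given a pair $(\xi,\beta)$ with $\beta$ Polish-valued and a copy $\xi'$ of $\xi$, some measurable function $\beta'$ of $\xi'$ and an independent uniform variable satisfies $(\xi',\beta')\overset d=(\xi,\beta)$. We also use the standard bound
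$$P\Big(\sup_{s\le U,\ |t-s|\le h}|B(t)-B(s)|>y\Big)\le C(1+U/h)\,e^{-cy^2/h}.\tag{1}$$

## 2. A deterministic lemma in Hilbert space

Let $\mathbb H=L^2(0,\infty)$. Put $f_0=0$ and $f_\ell(x)=(\ell/x)\mathbf 1_{x\ge\ell}$ for real $\ell>0$. These vectors span a dense subspace, and $\langle f_\ell,f_{\ell'}\rangle=\min(\ell,\ell')$. For $|\delta|\le1/2$ and $\ell\ge1$, put
$$f^\delta_\ell(x)=\frac{\ell+\delta}{x+\delta}\mathbf 1_{x\ge\ell},\qquad\text{so that}\qquad\langle f^\delta_\ell,f^\delta_{\ell'}\rangle=\min(\ell,\ell')+\delta .$$
Comparing inner products shows that
$$J_\delta f_\ell=f^\delta_{\ell+1}-f^\delta_1\qquad(\ell\ge0)$$
defines a linear isometry of $\mathbb H$ into itself, with range orthogonal to $f_1^\delta$. It is strongly continuous in $\delta$.

Given $\delta_1,\delta_2,\ldots\in[-\frac12,\frac12]$, define $\Phi_0=\mathrm{Id}$ and
$$\Phi_s=J_{\delta_1}\cdots J_{\delta_s},\qquad v_s=\Phi_{s-1}f_1^{\delta_s},\qquad V_s=\sum_{i=1}^sv_i,\qquad R_s=\sum_{i=1}^s\delta_i .$$
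The vector $v_s$ is orthogonal to the range of $\Phi_s$, which contains all later $v_i$. So the $v_s$ are orthogonal, with $\|v_s\|^2=1+\delta_s$. Moreover, $v_s$ is a continuous function of $\delta_1,\dots,\delta_s$ alone.

**Lemma 4.** *Suppose that $|R_t-R_s|\le\sqrt{t-s}$ for all integers $0\le s<t$. Then for all integers $t\ge1$,*
$$\|V_t-f_t\|^2\le C\Big(1+\sum_{m=1}^t\frac{(R_t-R_{t-m})^2}{m^2}\Big).$$

*Proof.* Fix $t$ and put $r_m=R_t-R_{t-m}$, so that $|r_m|\le\sqrt m$. In vector identities, $O(\cdot)$ refers to the norm.

**Step 1: telescoping.** The vector $V_s+\Phi_sf_{t-s}$ equals $f_t$ at $s=0$ and $V_t$ at $s=t$. By the definition of $J_\delta$, its increment from $s$ to $s+1$ is $\Phi_s(f^{\delta_{s+1}}_{t-s}-f_{t-s})$.

For $m\ge1$ let $k_m(x)=(x-m)_+/x^2$. Then $\|k_m\|\le m^{-1/2}$, and
$$f_m^\delta-f_m=\delta k_m-\frac{\delta^2}{x+\delta}\,k_m=\delta k_m+O(m^{-3/2}).$$
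Put $w_m=\Phi_{t-m}k_m$. Since $\delta_{t-m+1}=r_m-r_{m-1}$ and $\|r_tw_t\|\le1$, summation by parts gives
$$V_t-f_t=\sum_{m=1}^t(r_m-r_{m-1})w_m+O(1)=\sum_{m=1}^{t-1}r_m(w_m-w_{m+1})+O(1).\tag{2}$$

**Step 2: the differences.** With $\delta=\delta_{t-m}$ we have $w_m-w_{m+1}=\Phi_{t-m-1}(J_\delta k_m-k_{m+1})$. Direct integration gives $k_m=\int_m^\infty m\ell^{-3}f_\ell\,d\ell$. Hence
$$J_\delta k_m-k_{m+1}=-\frac{f_1^\delta}{2m}+z,\qquad z=\int_m^\infty m\ell^{-3}f^\delta_{\ell+1}\,d\ell-k_{m+1}.$$
The function $z$ vanishes for $x<m+1$. For $x\ge m+1$,
$$g(x):=xz(x)=\frac{xI(x)}{x+\delta}-1+\frac{m+1}x,\qquad I(x)=\int_m^{x-1}\frac{m(\ell+1+\delta)}{\ell^3}\,d\ell\in[0,2].$$
Thus $g(m+1)=0$ and, uniformly in $m$ and $\delta$,
$$g'(x)=\frac{\delta I(x)}{(x+\delta)^2}+m\Big(\frac{x}{(x-1)^3}-\frac1{x^2}\Big)-\frac1{x^2}=O(x^{-2}).$$
Therefore $z=\int_{m+1}^\infty\kappa_m(\ell)f_\ell\,d\ell$, where $\kappa_m(\ell)=g'(\ell)/\ell=O(\ell^{-3})$. Substituting into (2),
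$$V_t-f_t=-\sum_{m<t}\frac{r_m}{2m}\,v_{t-m}+\sum_{m<t}r_m\int_{m+1}^\infty\kappa_m(\ell)\,\Phi_{t-m-1}f_\ell\,d\ell+O(1).\tag{3}$$
By orthogonality, the first sum has squared norm at most $\sum_{m<t} r_m^2/m^2$.

**Step 3: a rough bound.** Since $\|f_\ell\|=\sqrt\ell$, the second sum in (3) has norm at most $C\sum_{m<t}|r_m|m^{-3/2}$. Using $|r_m|\le\sqrt m$ in both sums gives $\|V_t-f_t\|\le C\log(2+t)$ for every $t$.

Apply this bound to the shifted sequence $(\delta_{s+i})_{i\ge1}$, and then apply the isometry $\Phi_s$. As $\|f_\ell-f_{\lfloor\ell\rfloor}\|\le1$, we obtain
$$\big\|\Phi_sf_\ell-(V_{s+\lfloor\ell\rfloor}-V_s)\big\|\le C\log(2+\ell)\qquad(s\ge0,\ \ell\ge0).\tag{4}$$

**Step 4: the sharp bound.** In the second sum of (3), replace $\Phi_{t-m-1}f_\ell$ by $V_{t-m-1+\lfloor\ell\rfloor}-V_{t-m-1}$. By (4), the total error is at most
$$C\sum_{m\ge1}\sqrt m\int_{m+1}^\infty\ell^{-3}\log(2+\ell)\,d\ell=O(1).$$
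The sum now has the form $\sum_ib_iv_i$. The pair $(m,\ell)$ contributes to $b_i$ only if $\ell\ge m+1$ and $t-m\le i\le t-m-1+\ell$. These conditions force $\ell\ge\max(m,|i-t|)$. Consequently
$$|b_i|\le C\sum_{m<t}\frac{|r_m|}{(m+|i-t|)^2}\le C\sum_{m<t}\frac{|r_m|/m}{m+|i-t|}.$$
By Hilbert's inequality, the matrix $(1/(m+q))_{m\ge1,\,q\ge0}$ is bounded on $\ell^2$. So $\sum_ib_i^2\le C\sum_{m<t}r_m^2/m^2$. Orthogonality of the $v_i$ finishes the proof. ∎

## 3. Correcting the clock of a Brownian motion

Let $W$ be a Brownian motion for a filtration $(\mathcal G_u)$ satisfying the usual conditions. Let $D$ be a left-continuous adapted process with $D(0)=0$. Put
$$\omega(u,h)=\sup\{|D(u)-D(v)|:(u-h)_+\le v\le u\}.$$

**Proposition 5.** *Let $L,U>0$, and let $\Omega_0$ be an event on which*
$$\sum_{i\ge0}2^{-i}\,\omega(u,2^iL)^2\le L^2/8\quad\text{for all }u\ge0.\tag{5}$$
*On an extension there is a standard Brownian motion $B$, independent of $\mathcal G_0$, such that for all $y>0$,*
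$$P\Big(\Omega_0\cap\Big\{\sup_{u\le U}\ \sup_{t\ge0:\ |t-u-D(u)|\le L}|W(u)-B(t)|>y\Big\}\Big)\le C(1+U/L)\,e^{-cy^2/L}.$$

*Proof.* By Brownian scaling we may take $L=1$.

**A predictable grid.** Put $u_{-1}=u_0=0$. For $k\ge1$, let $\delta_k$ be the point of $[-\frac12,\frac12]$ nearest to $D(u_{k-2})-D(u_{k-1})$, and set $u_k=u_{k-1}+1+\delta_k$. Then $u_k$ is a stopping time and is $\mathcal G_{u_{k-1}}$-measurable. Hence
$$\xi_k=\frac{W(u_k)-W(u_{k-1})}{\sqrt{1+\delta_k}}$$
is standard normal and independent of $\mathcal G_{u_{k-1}}$. Construct $v_k,V_k,R_k$ from $(\delta_k)$ as in Section 2. The vectors $e_k=v_k/\sqrt{1+\delta_k}$ are orthonormal, and $e_k$ is $\mathcal G_{u_{k-1}}$-measurable.

On $\Omega_0$ we have $\omega(u,2)\le1/2$ for all $u$. So no truncation occurs in the definition of $\delta_k$, and
$$R_k=-D(u_{k-1}),\qquad u_k=k-D(u_{k-1}).\tag{6}$$
For $2^i\le m<2^{i+1}$ with $m\le k$, this gives $|R_k-R_{k-m}|\le\omega(u_{k-1},2^{i+2})$. By (5), it follows that $|R_k-R_{k-m}|\le\sqrt m$ and $\sum_m(R_k-R_{k-m})^2/m^2\le1/2$. Lemma 4 yields
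$$\|V_k-f_k\|\le C\quad\text{for all }k,\text{ on }\Omega_0.\tag{7}$$

**The new Brownian motion.** Let $N=\lceil2U\rceil$, and let $\Pi$ be the orthogonal projection onto $\{e_1,\dots,e_N\}^\perp$. Fix a deterministic orthonormal basis $(e_i')$ of $\mathbb H$. Take independent standard normal variables $(\xi_i')$, independent of $\mathcal G_\infty$. Define
$$Z(g)=\sum_{j=1}^N\langle g,e_j\rangle\xi_j+\sum_i\langle\Pi g,e_i'\rangle\xi_i'.$$
Suppose that $g$ is a bounded $\mathcal G_{u_N}$-measurable random vector and that $\langle g,e_j\rangle$ is $\mathcal G_{u_{j-1}}$-measurable for each $j\le N$. Integrating out first the $\xi'_i$ and then $\xi_N,\dots,\xi_1$ gives
$$E\big[\exp\big(\lambda Z(g)-\tfrac12\lambda^2\|g\|^2\big)\bigm|\mathcal G_0\big]=1\qquad(\lambda\in\mathbb C).\tag{8}$$

For deterministic $g$, this says that $Z(g)$ has law $N(0,\|g\|^2)$ given $\mathcal G_0$. Since $Z$ is linear, a continuous version of $B(t)=Z(f_t)$ is a standard Brownian motion independent of $\mathcal G_0$.

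For $k\le N$, (8) also applies to $g=f_k-V_k$, because
$$\langle g,e_j\rangle=\langle f_k,e_j\rangle-\sqrt{1+\delta_j}\,\mathbf 1_{j\le k}$$
is $\mathcal G_{u_{j-1}}$-measurable. For this $g$ we have $Z(g)=B(k)-W(u_k)$. By (7), (8) and Markov's inequality,
$$P\big(\Omega_0\cap\{|B(k)-W(u_k)|>y\}\big)\le2e^{-cy^2}.\tag{9}$$

**Intermediate times.** Let $u\le U$ and $|t-u-D(u)|\le1$. Choose $k$ with $u_k\le u<u_{k+1}$. Since $u_k\ge k/2$, we have $k\le N$. On $\Omega_0$, (6) gives
$$|t-k|\le1+(u-u_k)+|D(u)-D(u_{k-1})|\le4.$$
The oscillations of $W$ on $[u_k,u_k+2]$ and of $B$ on $[(k-4)_+,k+4]$ have Gaussian tails. Combine this with (9) and sum over $k\le N$. ∎

## 4. Proof of Theorem 3

**Lemma 6.** *Let $X$ be centered with law $\nu$, and suppose that $E(\pm X-y)_+\le P(\pm X>y)$ for all $y\ge0$. There is a Brownian stopping time $\theta$, depending measurably on $\nu$, with $W(\theta)\sim\nu$, $E\theta=EX^2$, and*
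$$E(\theta-y)_+\le C\,P(\theta>y)\quad(y\ge0),\qquad Ee^{\lambda\theta}-1\le C\lambda\,E\theta\quad(0\le\lambda\le c).\tag{10}$$

*Proof.* We use the Azéma–Yor theorem [AY]. For an integrable law $\nu'$, let $\Psi(y)$ be the mean of $\nu'$ conditioned on $[y,\infty)$, with $\Psi(y)=y$ if that set has no mass. Start a Brownian motion at the mean of $\nu'$, and stop it when its running maximum is first at least $\Psi$ of its current position. The stopped value has law $\nu'$.

If $X=0$ a.s., take $\theta=0$. Otherwise let $\nu_+$ and $\nu_-$ be the laws of $X$ given $X>0$ and given $X\le0$. Their means satisfy $-1\le a_-<0<a_+\le1$. Run $W$ until it hits $\{a_-,a_+\}$. It hits $a_+$ first with probability $P(X>0)$. From $a_+$, embed $\nu_+$ by the Azéma–Yor rule. From $a_-$, embed $\nu_-$ by the mirror image of that rule. This defines $\theta$, and $W(\theta)\sim\nu$.

For $\nu_+$ we have $\Psi(y)=a_+$ when $y\le0$, and $\Psi(y)\le y+1$ when $y\ge0$. So this second stage ends no later than the first fall of size $1$ from its running maximum. Likewise, the stage for $\nu_-$ ends no later than the first rise of size $1$.

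Hence $\theta\le u+1$ whenever the increments of $W$ over the three thirds of $[u,u+1]$ are respectively $>2$, $>1$ and $<-1$. By the Markov property,
$$P(\theta>u+1)\le(1-c)\,P(\theta>u)\qquad(u\ge0).$$
Insert this in $E(\theta-y)_+=\int_y^\infty P(\theta>u)\,du$ and $Ee^{\lambda\theta}-1=\lambda\int_0^\infty e^{\lambda u}P(\theta>u)\,du$ to get (10). Wald's identity gives $E\theta=EX^2$. ∎

We also need a discrete form of Khas'minskii's lemma.

**Lemma 7.** *Let $b_1,\dots,b_n\ge0$ be adapted to $(\mathcal H_j)$, with $E[\sum_{i>j}b_i\mid\mathcal H_j]\le1/2$ for all $j\ge0$. Then $E[\prod_{i>S}(1+b_i)\mid\mathcal H_S]\le2$ for every stopping time $S\le n$.*

*Proof.* Work on $\{S=j\}$ and expand the product. Summing over the largest index first shows that the terms of degree $k$ have total conditional expectation at most $2^{-k}$. ∎

We now prove Theorem 3. By scaling, take $K=1$.

**Step 1: embedding.** Put $Y_j=(X_j,t_j)$. Conditions (M1)–(M3) persist if $\mathcal F_j$ is replaced by $\sigma(\zeta,Y_1,\dots,Y_j)$. By the transfer theorem, it suffices to couple a copy of $(\zeta,Y_1,\dots,Y_n)$ with $B$.

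Take a copy of $\zeta$, uniform variables $\epsilon_1,\dots,\epsilon_n$ and a Brownian motion $W$, all independent. Let $(\mathcal G_u)$ be the usual augmentation of the filtration generated by $\zeta$, all the $\epsilon_j$, and $W|_{[0,u]}$. Start with $\tau_0=0$.

At stage $j$, apply Lemma 6 to $W(\tau_{j-1}+\cdot)-W(\tau_{j-1})$ and to the conditional law of $X_j$ given $\zeta,Y_1,\dots,Y_{j-1}$. This produces a duration $\theta_j$ and a value $X_j$. Put $\tau_j=\tau_{j-1}+\theta_j$. Then use $\epsilon_j$ to sample $t_j$ from its conditional law given $\zeta,Y_1,\dots,Y_{j-1},X_j$.

The resulting sequence has the required law, $M_j=W(\tau_j)$, and $Y_j$ is $\mathcal G_{\tau_j}$-measurable. Let $\mathcal H_j=\sigma(\zeta,Y_i,\theta_i:i\le j)$. By the strong Markov property, (M2) and (M3) hold for $(\mathcal H_j)$, and the conclusions of Lemma 6 hold for $\theta_j$ given $\mathcal H_{j-1}$. Define
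$$D_j=t_j-\tau_j,\qquad N_j=E[D_n\mid\mathcal H_j].$$
Since $E[\tau_n-\tau_j\mid\mathcal H_j]=E[(M_n-M_j)^2\mid\mathcal H_j]$, condition (M3) gives
$$|N_j-D_j|\le1.\tag{11}$$

**Step 2: one unit of Brownian time.** For an integer $u\ge0$, let $J(u)$ be the first $j$ with $\tau_j\ge u$, or $n$ if there is none. This is an $(\mathcal H_j)$-stopping time. Put
$$I_i=\mathbf 1\{u\le\tau_{i-1}<u+1\}=\mathbf 1\{J(u)<i\le J(u+1)\},\qquad A_u=\sum_{i=1}^nI_i(\theta_i+\Delta t_i).$$
We claim that
$$E[e^{cA_u}\mid\mathcal H_{J(u)}]\le2.\tag{12}$$

For every $j$,
$$\sum_{i>j}I_i\theta_i\le1+\sum_{i>j}I_i(\tau_i-u-1)_+ .$$
At most one $i$ has both $I_i=1$ and $\tau_i>u+1$. So the first bound in (10) gives $E[\sum_{i>j}I_i\theta_i\mid\mathcal H_j]\le C$.

The set $\{i:I_i=1\}$ is an interval. By (11), $\sum_{i>j}I_i(D_i-D_{i-1})$ therefore differs by at most $2$ from the martingale transform $\sum_{i>j}I_i(N_i-N_{i-1})$. Hence also $E[\sum_{i>j}I_i\Delta t_i\mid\mathcal H_j]\le C$.

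Now use the second bound in (10), condition (M2), and the inequality $e^{\lambda s}-1\le\lambda(e^s-1)$ for $0\le\lambda\le1$. They show that, for a small absolute $\lambda>0$, Lemma 7 applies to $b_i=I_i(e^{\lambda\theta_i}-1)$ and to $b_i=I_i(e^{\lambda\Delta t_i}-1)$. The Cauchy–Schwarz inequality then gives (12).

**Step 3: oscillations.** For integers $0\le a\le b$, put
$$\operatorname{osc}(a,b)=\max_{J(a)\le i,j\le J(b)}|D_i-D_j|.$$
The martingale $(N_{J(u)})_u$ has increments at most $A_u+2$ in absolute value. By (12), their conditional moment generating functions are at most $e^{C\lambda^2}$ for $|\lambda|\le c$. Also $|D_j-N_{J(u)}|\le A_u+1$ when $J(u)\le j\le J(u+1)$. The exponential maximal inequality and a union bound for the $A_u$ give, for $h\ge\max(1,b-a)$,
$$P\big(\operatorname{osc}(a,b)>y\mid\mathcal H_{J(a)}\big)\le C\exp\big(-c\min(y^2/h,\,y)\big).\tag{13}$$
Here the union bound contributes $Che^{-cy}$, which is absorbed when $y^2\ge h$. When $y^2<h$, (13) is trivial.

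**Step 4: all scales together.** Set
$$U=\lceil2(2+Et_n)e^x\rceil,\qquad L=\lceil C_1\log U\rceil,$$
where $C_1$ is a large absolute constant. For an integer $w\in[1,U]$ and $l\ge0$, put
$$w_0=w,\qquad w_{l+1}=(w-2^{l+2}L)_+,\qquad O_l=\operatorname{osc}(w_{l+1},w_l),\qquad \eta_l=\min\Big(\frac{O_l^2}{2^lL},\,L\Big).$$
The variable $\eta_l$ is $\mathcal H_{J(w_l)}$-measurable, and it vanishes for $l\ge\log_2U$. For $0\le z<L$, apply (13) with $h=2^{l+2}L$ and $y=\sqrt{z2^lL}\ge z$. This gives
$$P(\eta_l>z\mid\mathcal H_{J(w_{l+1})})\le Ce^{-cz},$$
and the bound is trivial for $z\ge L$. Successive conditioning yields $E\exp(c\sum_l\eta_l)\le U^C$.

Let $\Omega_0$ be the event on which the following hold:

- $\tau_n<U$;
- $A_u\le L/2$ for all integers $0\le u<U$;
- $\sum_l\eta_l\le L/100$ for all integers $w\in[1,U]$.

Since $E\tau_n\le Et_n+1$, Markov's inequality and (12) give
$$P(\Omega_0^c)\le\tfrac12e^{-x}+U^Ce^{-cL}.\tag{14}$$
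On $\Omega_0$ no $\eta_l$ is truncated, so $\sum_l2^{-l}O_l^2\le L^2/100$. By Young's convolution inequality,
$$\sum_{i\ge0}2^{-i}\Big(\sum_{l\le i}O_l\Big)^2\le(1-2^{-1/2})^{-2}\,\frac{L^2}{100}\le\frac{L^2}8.\tag{15}$$

**Step 5: conclusion.** Let $j(0)=0$ and $j(u)=\max\{j:\tau_j<u\}$ for $u>0$. Then $D(u)=D_{j(u)}$ is left-continuous and $(\mathcal G_u)$-adapted. We verify (5) on $\Omega_0$.

On that event every $\theta_i$ is at most $L$. Hence $J(a)\le j(v)\le J(w)$ for all nonnegative integers $a\le(v-L)_+$ and $w\ge v$. For $0<u\le U$ and $w=\lceil u\rceil$, it follows that
$$\omega(u,2^iL)\le\operatorname{osc}(w_{i+1},w)\le\sum_{l\le i}O_l .$$
For $u>U$ we have $\omega(u,h)\le\omega(U,h)$, because $D$ is constant on $[U,\infty)$. So (15) gives (5).

The steps between the indices $j(\tau_j)$ and $j$ start at one of at most two Brownian times. They are therefore counted in at most two of the $A_u$. Thus on $\Omega_0$,
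$$|t_j-\tau_j-D(\tau_j)|=|D_j-D_{j(\tau_j)}|\le L.$$
Apply Proposition 5 with $y=L$, and evaluate at $u=\tau_j$, $t=t_j$. Together with (14), this gives
$$P\Big(\max_j|M_j-B(t_j)|>L\Big)\le\tfrac12e^{-x}+U^Ce^{-cL}\le e^{-x}$$
when $C_1$ is large. Finally, $L\le C(x+\log(2+Et_n))$, and $B$ is independent of $\zeta$ because $\zeta$ is $\mathcal G_0$-measurable. ∎

## 5. Proof of Theorem 1

The dynamical martingales run backwards in time. The next lemma turns backward couplings on finite intervals into a forward ASIP.

**Lemma 8.** *Let $(d_j)_{j\ge0}$ be real random variables. Let $0=s_0\le s_1\le\cdots$ be numbers with bounded increments and $s_n\to\infty$. Suppose that for each $n$ there is, on some extension, a Brownian motion $B^n$ independent of $(d_j)_{j\ge n}$ with*
$$P\Big(\max_{k\le n}\Big|\sum_{j=k}^{n-1}d_j-B^n(s_n-s_k)\Big|>C\log(2+s_n)\Big)\le\frac C{2+s_n}.$$
*Then, on an extension, $\sum_{j<n}d_j=B(s_n)+O(\log s_n)$ a.s. for some Brownian motion $B$.*

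*Proof.* Let $n_0=0$, and for $i\ge1$ let $n_i$ be the first $n$ with $s_n\ge\exp(2^i)$. By the transfer theorem, realize $B^{n_i}$ as a function of $(d_j)_{j\ge n_{i-1}}$ and a new independent uniform variable $\epsilon_i$, preserving its joint law with $(d_j)_{j\ge n_{i-1}}$.

Then $B^{n_i}$ is independent of $\big((d_j)_{j\ge n_i},\epsilon_{i+1},\epsilon_{i+2},\dots\big)$, which determines all the later Brownian motions. So the $B^{n_i}$ are mutually independent.

Put $\ell_i=s_{n_i}-s_{n_{i-1}}$. Concatenate the paths $t\mapsto B^{n_i}(\ell_i)-B^{n_i}(\ell_i-t)$, $0\le t\le\ell_i$, to obtain a Brownian motion $B$. By the Borel–Cantelli lemma, the maximal error within block $i$ is almost surely $O(2^i)$. For $n_{i-1}<n\le n_i$ the accumulated error is therefore $O(2^i)$, while $\log s_n\ge2^{i-1}$ for $i\ge2$. ∎

*Proof of Theorem 1.* We may assume $\mu_j(\phi_j)=0$. Let $\mathcal B_j=\sigma(\mathcal T_j)$. These $\sigma$-algebras decrease, and
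$$E[f\circ\mathcal T_j\mid\mathcal B_k]=(Q_k\cdots Q_{j+1}f)\circ\mathcal T_k\qquad(k\ge j).$$
Define $h_0=0$ and
$$h_{j+1}=Q_{j+1}(\phi_j+h_j),\qquad d_j=(\phi_j+h_j)\circ\mathcal T_j-h_{j+1}\circ\mathcal T_{j+1},\qquad s_n=\sum_{j<n}Ed_j^2 .$$
By (ML), $\sup_j\|h_j\|<\infty$. The $d_j$ are uniformly bounded, $d_j$ is $\mathcal B_j$-measurable, and $E[d_j\mid\mathcal B_{j+1}]=0$. The decomposition $S_n=\sum_{j<n}d_j+h_n\circ\mathcal T_n$ is orthogonal. Hence
$$S_n=\sum_{j<n}d_j+O(1),\qquad\sigma_n^2=s_n+O(1).\tag{16}$$
For $j<k$,
$$E[d_j^2\mid\mathcal B_k]=E\big[(\phi_j+h_j)^2\circ\mathcal T_j-h_{j+1}^2\circ\mathcal T_{j+1}\bigm|\mathcal B_k\big].$$
By (ML), this differs from $Ed_j^2$ by at most $C(a_{k-j}+a_{k-j-1})$, where $a_0:=1$. Summing over $j$,
$$\sup_k\Big\|\sum_{j<k}E[d_j^2\mid\mathcal B_k]-s_k\Big\|_\infty<\infty.\tag{17}$$

Fix $n$, and take
$$\mathcal F_i=\mathcal B_{n-i},\qquad X_i=d_{n-i},\qquad t_i=s_n-s_{n-i},\qquad\zeta=(d_j)_{j\ge n}.$$
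Boundedness gives (M1) and (M2), and (17) gives (M3), with $K$ independent of $n$.

**(a)** Theorem 3 with $x=\log(2+s_n)$ verifies the hypothesis of Lemma 8. Put $Z_j=B(s_{j+1})-B(s_j)$. The assertions about the $Z_j$ follow from (16). By (1), (16) and the Borel–Cantelli lemma, $B(\sigma_n^2)-B(s_n)=O(\sqrt{\log s_n})$ a.s. This proves (a).

**(b)** Use Theorem 3 with $x=p\log(2+s_n)$. Reverse its Brownian motion on $[0,s_n]$ and continue it independently to obtain $B$. Then
$$\mathcal E=\max_{k\le n}\Big|\sum_{j<k}d_j-B(s_k)\Big|$$
is at most $C_p\log(2+s_n)$ outside an event of probability at most $(2+s_n)^{-p}$.

Lemma 7 applies to $b_i=X_i^2/(2s_n+2K^2)\le1/2$ and gives $E\exp(\frac12\sum_ib_i)\le2$. By the Burkholder and Doob inequalities, $\|\mathcal E\|_{2p}\le C_p\sqrt{2+s_n}$. By Cauchy–Schwarz, the exceptional event contributes $O(1)$ to $\|\mathcal E\|_p$. Now (16) and (1) give (b). ∎

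## 6. Proof of Theorem 2

Exponential moments alone do not imply (M1). We recover (M1) by grouping the increments into blocks of independent geometric lengths.

**Proposition 9.** *Let $(M_j,\mathcal F_j)_{j\ge0}$ be a martingale with differences $X_j$, and let $(t_j)$ be adapted, with $M_0=t_0=0$. Suppose that for some $K\ge1$,*
$$\Delta t_j\ge1/K,\qquad E\big[e^{(|X_j|+\Delta t_j)/K}\mid\mathcal F_{j-1}\big]\le2,$$
*and that $M_j^2-t_j+q_j$ is a martingale for some adapted $q_j$ with $|q_j|\le K$. Let $\zeta$ be as in Theorem 3. For each $n\ge2$ there is, on an extension, a Brownian motion $B$ independent of $\zeta$ with*
$$P\Big(\max_{j\le n}|M_j-B(t_j)|>C\log n\Big)\le C/n,$$
*where $C$ depends only on $K$.*

*Proof.* **Choice of block length.** For an integer $N\ge4K^2$, the increment $Z=M_{j+N}-M_j$ satisfies
$$E[Z^2\mid\mathcal F_j]\ge N/K-2K\ge N/(2K),\qquad E[Z^4\mid\mathcal F_j]\le CN^2,$$
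the latter by Burkholder's inequality. Hölder's inequality gives $E[Z_+\mid\mathcal F_j]=\frac12E[|Z|\mid\mathcal F_j]\ge c\sqrt N$. By the Paley–Zygmund inequality,
$$P(Z\ge c_1\sqrt N\mid\mathcal F_j)\ge c_1,$$
where $c_1\in(0,1)$ depends only on $K$. Fix $N$ so large that $z_0=c_1\sqrt N$ satisfies $e^{z_0/(2K)}\ge2/c_1$. Put $p=1/(2N)$. Let $G$ be independent of $\mathcal F_\infty$, with $P(G=j)=p(1-p)^j$ for $j\ge0$.

**One block satisfies (M1).** Work conditionally on $\mathcal F_0$, and put $\pi(y)=P(M_G>y)$. Since $G$ is memoryless and $P(G\ge N)\ge1/2$, for all real $y$ we have
$$\pi(y+z_0)\ge\tfrac12P(M_{G+N}>y+z_0)\ge\tfrac12c_1\pi(y).$$
Iterating,
$$\pi(y-z)\le Ce^{z/(2K)}\pi(y)\qquad(z\ge0).\tag{18}$$

Fix $y\ge0$, and let $S$ be the first $j$ with $M_j>y$. Then
$$(M_G-y)_+\le\mathbf 1_{S\le G}\big(|M_G-M_S|+(M_S-y)\big).$$
By memorylessness, the first term has expectation at most
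$$C\,P(S\le G)=Cp^{-1}P(S=G)\le Cp^{-1}\pi(y).$$
For the second term, use $E[(X_{j+1}-a)_+\mid\mathcal F_j]\le2Ke^{-a/K}$ and then (18):
$$\begin{aligned}E[M_S-y;\,S\le G]&\le\sum_{j\ge0}P(G\ge j)\,E[(M_{j+1}-y)_+;\,M_j\le y]\\&\le\frac{2K}p\,E\big[e^{-(y-M_G)/K};\,M_G\le y\big]\\&\le C\sum_{k\ge0}e^{-k/K}\pi(y-k-1)\le C\pi(y).\end{aligned}$$
So $E(M_G-y)_+\le C\,P(M_G>y)$. The same argument applies to $-M$.

**Blocking.** Let $G_1,G_2,\dots$ be independent copies of $G$, independent of $\mathcal F_\infty$. Put
$$\Gamma_i=G_1+\dots+G_i,\qquad M_i'=M_{\Gamma_i},\qquad t_i'=t_{\Gamma_i}.$$
Let $\mathcal F_i'$ record $G_1,\dots,G_i$ and the original filtration up to time $\Gamma_i$. Given $\mathcal F'_{i-1}$, the process restarted at $\Gamma_{i-1}$ satisfies the original hypotheses. So the martingale $M'$ satisfies (M1) with any sufficiently large constant $K'$.

Let $\Lambda_i$ be the sum of $|X_j|+\Delta t_j$ over block $i$. For small $\lambda>0$, Jensen's inequality gives
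$$E[e^{\lambda\Lambda_i}\mid\mathcal F'_{i-1}]\le E\,2^{\lambda KG}\le C.$$
Also $E[\Delta t_i'\mid\mathcal F'_{i-1}]\ge EG/K\ge1/K$. A second-order expansion of the exponential therefore gives (M2) for large $K'$. Finally, $(M_i')^2-t_i'+q_{\Gamma_i}$ is a martingale, which gives (M3).

Apply Theorem 3 to the first $n$ blocks, with $x=\log n$; note that $Et_n'\le Cn$. Since $EG\ge2$, Chebyshev's inequality gives $P(\Gamma_n<n)\le C/n$. Also $\max_{i\le n}\Lambda_i\le C\log n$ outside an event of probability $C/n$. This bound and (1) control the indices inside the blocks. ∎

*Proof of Theorem 2.* Decrease $\eta$ so that $\phi$ is $\eta$-Hölder, and write $\|\cdot\|_\eta$ for the Hölder norm on $Y$. Let $y_a$ be the preimage of $y$ under $F$ in $a\in\mathcal A$. We use the following standard facts about the transfer operator $Q$ of $(F,\mu_Y)$; see [AD] and [KKM1, Section 2]. For some $\gamma<1$,
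$$Qg(y)=\sum_ap_a(y)g(y_a),\qquad\|p_a\|_\eta\le C\,m(a),\qquad\|Q^kg-\mu_Y(g)\|_\eta\le C\gamma^k\|g\|_\eta .$$
Suppose that, for every $a$, the function $y\mapsto g(y_a)$ has Hölder norm at most $Cr(a)^2$. Then $Qg$ is Hölder. If also $\mu_Y(g)=0$, then $\sum_{k\ge1}Q^kg$ converges in Hölder norm.

**Two decompositions.** The induced observable $\bar\phi=\sum_{k<r}\phi\circ T^k$ has $\mu_Y$-mean zero, and $y\mapsto\bar\phi(y_a)$ has Hölder norm at most $Cr(a)$. Put
$$\chi=\sum_{k\ge1}Q^k\bar\phi,\qquad\psi=\bar\phi+\chi-\chi\circ F,\qquad\sigma^2=\frac{\mu_Y(\psi^2)}{\mu_Y(r)}.$$
Then $Q\psi=0$, and $y\mapsto\psi(y_a)$ has Hölder norm at most $Cr(a)$. Consequently
$$q=\sum_{k\ge1}Q^k(\psi^2-\sigma^2r)$$
is bounded, and $q=Q(\psi^2-\sigma^2r+q)$.

**The backward chain.** Let $(z_j)_{j\in\mathbb Z}$ be a stationary two-sided orbit of the tower map on $\{(y,\ell):0\le\ell<r(y)\}$, whose invariant measure is the normalized product of $\mu_Y$ and counting measure. Put $d_j=\phi(T^\ell y)$ when $z_j=(y,\ell)$. Then $(d_j)_{j\ge0}$ has the law of $(\phi\circ T^j)_{j\ge0}$ under $\mu$. The height of the column containing $z_j$ has an exponential tail.

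If $\sigma=0$, then $\psi=0$ a.e., and the sums over complete columns telescope. So $|\sum_{j<n}d_j|$ is at most a constant times the sum of the heights of the columns containing $z_0$ and $z_n$. This is $O(\log n)$ a.s., as required.

Now let $\sigma>0$ and fix $n\ge2$. Given $z_n=(y_0,\ell)$, the backward orbit first descends to $(y_0,0)$. It then descends the complete columns over points $y_1,y_2,\dots$, where $Fy_j=y_{j-1}$ and $(y_j)$ is a Markov chain with transition operator $Q$. Set $\mathcal F_j=\sigma(z_n,y_1,\dots,y_j)$ and
$$M_j=\sum_{i=1}^j\psi(y_i),\qquad\rho_j=\sum_{i=1}^jr(y_i),\qquad t_j=\sigma^2\rho_j,\qquad q_j=q(y_j),\qquad\zeta=z_n .$$
The identities for $\psi$ and $q$ show that $M_j$ and $M_j^2-t_j+q_j$ are martingales. We have $\Delta t_j\ge\sigma^2$. Since $|\psi|\le Cr$ and $p_a\le Cm(a)$, the conditional exponential moment bound of Proposition 9 holds for a large $K$ independent of $n$. Let $B^n$ be the Brownian motion given by that proposition. It is independent of $z_n$, and hence of $(d_j)_{j\ge n}$.

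**Returning to the original time.** Outside an event of probability $C/n$, the heights $r(y_0),\dots,r(y_{n+1})$ are all at most $C\log n$. For $k\le n$, choose $j\le n$ with $\rho_j\le k<\rho_{j+1}$. Since $\phi$ is bounded and $M_j=\sum_{i=1}^j\bar\phi(y_i)+\chi(y_j)-\chi(y_0)$, we get
$$\Big|\sum_{i=n-k}^{n-1}d_i-M_j\Big|\le C\log n,\qquad|\sigma^2k-t_j|\le C\log n .$$
With Proposition 9 and (1), this verifies the hypothesis of Lemma 8 for $s_n=\sigma^2n$. That lemma and the transfer theorem complete the proof. ∎

## 7. Scope and sharpness

### The setting of [HNTV]

There the maps act on one space $(\mathcal X,m)$, with transfer operators $P_j$ relative to $m$. The space $\mathcal V$ is, for instance, BV, Hölder or quasi-Hölder. Theorem 3.1 of [HNTV] works under the assumptions of [CR, Theorem 5.1], and uses three properties:

- the uniform Lasota–Yorke inequality (DFLY);
- the lower bound (LB), namely $\varrho_j:=P_j\cdots P_11\ge c>0$;
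- the decay $\|P_{j+k}\cdots P_{j+1}f\|\le C\gamma^k\|f\|$ when $m(f)=0$, with $\gamma<1$.

The third property is not listed in the statement of that theorem in the 2014 version, but it underlies the bound on $\|h_n\|$ used in the proof. Some mixing assumption is necessary: two disjoint copies of the doubling map satisfy (DFLY) and (LB), yet allow $S_n=\pm n$.

Take $\mu_j=\varrho_jm$. By (DFLY) and (LB), both $\varrho_j$ and $1/\varrho_j$ are bounded in $\mathcal V$. Since
$$Q_{j+k}\cdots Q_{j+1}f-\mu_j(f)=\varrho_{j+k}^{-1}\,P_{j+k}\cdots P_{j+1}\big((f-\mu_j(f))\varrho_j\big),$$
(ML) holds. So Theorem 1 improves [HNTV, Theorem 3.1] in three ways:

- The assumption $\sigma_n\ge n^{1/4+\delta}$ becomes $\sigma_n\to\infty$.
- The error $o(\sigma_n^{1-\beta})$ becomes $O(\log\sigma_n)$.
- The variance mismatch $O(\sigma_n)$ becomes $O(1)$.

The same computation gives (ML) in the setting of [DH], for the equivariant measures provided by their sequential Ruelle–Perron–Frobenius theorem. Theorems 4.1 and 5.1 of [HNTV] assume (ML) directly, with exponentially decaying $a_k$.

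### Shrinking targets

Let $(T,\mu)$ be an interval map satisfying (ML) on BV. Let $\phi_j=\mathbf 1_{A_j}$ for intervals $A_j$, not necessarily nested, with $\mu(A_j)\to0$ and $E_n=\sum_{j<n}\mu(A_j)\to\infty$.

For $i<j$, the covariance of $\phi_i\circ T^i$ and $\phi_j\circ T^j$ is at most $Ca_{j-i}\mu(A_j)$ in absolute value. It is also at least $-\mu(A_i)\mu(A_j)$. By dominated convergence, $\sum_{i<j}\min(\mu(A_i),Ca_{j-i})\to0$ as $j\to\infty$. Hence $(1-o(1))E_n\le\sigma_n^2\le CE_n$.

Theorem 1 therefore gives the error $O(\log E_n)$. In the critical case $\mu(A_n)=1/n$, which [HNTV] could not treat, the error is $O(\log\log n)$.

### Sharpness

The following argument is classical and goes back to Bártfai and to Erdős and Rényi. Suppose that $|S_{k+1}-S_k|\le A$ for all $k$. Let $\sigma>0$, and let $B$ be any Brownian motion on the same space.

Put $h=\lfloor\beta\log n\rfloor$. For large $n$, each of the $\lfloor n/h\rfloor$ independent increments $B(\sigma^2(i+1)h)-B(\sigma^2ih)$ exceeds $\sigma\sqrt{h\log n}$ with probability at least $n^{-2/3}$. By the Borel–Cantelli lemma, almost surely at least one of them does so for every large $n$. Then
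$$2\max_{k\le n}|S_k-B(\sigma^2k)|\ge\big(\sigma\sqrt\beta-A\beta-o(1)\big)\log n,$$
and the coefficient is positive for small $\beta$. So in Theorem 2 the error $o(\log n)$ is impossible for every observable with $\sigma>0$.

For Theorem 1, take the doubling map. Let $\phi_j=\mathbf 1_{[0,1/2)}-\mathbf 1_{[1/2,1)}$ for $j$ in an arbitrary infinite set, and $\phi_j=0$ otherwise. Then $S_n$ is a simple random walk evaluated at time $\sigma_n^2$. So $O(\log\sigma_n)$ cannot be replaced by $o(\log\sigma_n)$, however slowly the variance grows.

## References

[AD] J. Aaronson, M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps, *Stoch. Dyn.* 1 (2001).

[AY] J. Azéma, M. Yor, Une solution simple au problème de Skorokhod, *Séminaire de Probabilités XIII*, Lecture Notes in Math. 721 (1979).

[BLW] I. Berkes, W. Liu, W. B. Wu, Komlós–Major–Tusnády approximation under dependence, *Ann. Probab.* 42 (2014).

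[CDKM] C. Cuny, J. Dedecker, A. Korepanov, F. Merlevède, Rates in almost sure invariance principle for quickly mixing dynamical systems, *Stoch. Dyn.* 20 (2020); arXiv:1811.09094.

[CR] J.-P. Conze, A. Raugi, Limit theorems for sequential expanding dynamical systems on $[0,1]$, *Contemp. Math.* 430 (2007).

[DH] D. Dolgopyat, Y. Hafouta, Rates of convergence in CLT and ASIP for sequences of expanding maps, arXiv:2401.08802.

[FW] N. Fleming-Vázquez, Z. Wang, Rates in the weak invariance principle for slowly mixing sequential dynamical systems, arXiv:2611.12263.

[HNTV] N. Haydn, M. Nicol, A. Török, S. Vaienti, Almost sure invariance principle for sequential and non-stationary dynamical systems, *Trans. Amer. Math. Soc.* 369 (2017); arXiv:1406.4266. Theorem numbers refer to the 2014 arXiv version.

[Ka] O. Kallenberg, *Foundations of Modern Probability*, 2nd ed., Springer, 2002.

[KKM1] A. Korepanov, Z. Kosloff, I. Melbourne, Explicit coupling argument for non-uniformly hyperbolic transformations, *Proc. Roy. Soc. Edinburgh Sect. A* 149 (2019).

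[KKM2] A. Korepanov, Z. Kosloff, I. Melbourne, Martingale–coboundary decomposition for families of dynamical systems, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 35 (2018).

[KMT] J. Komlós, P. Major, G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF, I and II, *Z. Wahrsch. Verw. Gebiete* 32 (1975) and 34 (1976).

[Ko] A. Korepanov, Rates in almost sure invariance principle for dynamical systems with some hyperbolicity, *Comm. Math. Phys.* 363 (2018); arXiv:1703.09176.

[LW] Z. Liu, Z. Wang, Wasserstein convergence rates in the invariance principle for sequential dynamical systems, arXiv:2307.13913.

[MR] F. Merlevède, E. Rio, Strong approximation for additive functionals of geometrically ergodic Markov chains, *Electron. J. Probab.* 20 (2015).

[UZ] A. S. Üstünel, M. Zakai, Random rotations of the Wiener path, *Probab. Theory Related Fields* 103 (1995).
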